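\documentclass[a4paper,11pt]{amsart}
\usepackage[text={430pt,670pt},centering]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Zd}{\mathbb Z^d}
\newcommand{\C}{\mathscr C}
\newcommand{\LL}{\mathcal L}
\newcommand{\EE}{\mathcal E}
\newcommand{\DD}{\mathcal D}
\newcommand{\GG}{\mathcal G}
\newcommand{\FF}{\mathcal F}
\newcommand{\RR}{\mathcal R}
\newcommand{\WW}{\mathcal W}
\newcommand{\p}{\mathfrak p}
\newcommand{\q}{\mathsf q}
\newcommand{\cc}{\mathbf c}
\newcommand{\gap}{\mathfrak g}
\newcommand{\ep}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\Id}{\mathrm{Id}}

\title[Optimal strong approximation on percolation]{The optimal coupling between Brownian motion and random walk on the infinite percolation cluster}
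\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For supercritical Bernoulli bond percolation on $\Zd$, we determine how closely the random walk on the infinite cluster can be coupled with its limit Brownian motion. For $d\ge3$, the smallest possible distance between the paths during $[0,T]$ is of exact order $(\log T)^{\frac{2d-1}{2d-2}}$, both in mean and almost surely. For $d=2$ it is $(\log T)^{\frac32+o(1)}$. This improves the bound $T^{\frac13+o(1)}$ of Gu, Su and Xu.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Strong approximation}
Donsker's theorem compares a sum of i.i.d.\ variables with Brownian motion after rescaling. Strong approximation asks for a coupling that keeps the unscaled paths as close as possible up to time $n$. The Skorokhod embedding gives an error $n^{1/4+o(1)}$. Under exponential moments, Koml\'os, Major and Tusn\'ady \cite{KMT} obtained $O(\log n)$, and Zaitsev \cite{Zai} extended this to random vectors. By a result of B\'artfai \cite{Bart}, the logarithm cannot be improved. Here we find the corresponding optimal rate on the infinite percolation cluster.

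\subsection{Random walks on the infinite percolation cluster}
Let $d\ge2$, and open each edge of $\Zd$ independently with probability $\p\in(\p_c(d),1)$. Write $\omega$ for the configuration, $\mathbb P$ for its law, $\C$ for the infinite cluster and $\theta$ for its density. The variable-speed random walk $(S_t)$ crosses each open edge at its position at rate one. For almost every $\omega$ it rescales to a Brownian motion $\bar B$ with deterministic covariance $\bar\sigma^2\Id$; see \cite{SS,BB,MP,ABDH}.

Biskup \cite{Bis} asked for quantitative versions of this theorem. For random conductances, rates for one-time marginals were obtained in \cite{Mou,AN}. On the cluster, the homogenization theory of Armstrong and Dario \cite{AD} led to the corrector bounds of Dario \cite{Dar} and the local limit theorem of Dario and Gu \cite{DG}. Combining the latter with optimal transport, Gu, Su and Xu \cite{GSX} coupled the paths with mean error $T^{1/3+o(1)}$. They suggested $\log T$ as a candidate for the optimal rate.

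\subsection{Main results}
Set
\[
\alpha=\frac{2d-1}{2d-2}.
\]

\begin{theorem}\label{t.upper}
For almost every $\omega$ and every $y\in\C$, there is a coupling of $(S_t)_{t\ge0}$ and $(\bar B_t)_{t\ge0}$, both started from $y$, such that for every $\delta>0$ and all sufficiently large $T$,
\[
\mathbb E^\omega\Big[\sup_{t\le T}|S_t-\bar B_t|\Big]\le
\begin{cases}C(\log T)^{\alpha},&d\ge3,\\ (\log T)^{\frac32+\delta},&d=2.\end{cases}
\]
Here $C=C(d,\p)$. Almost surely, the supremum itself obeys the same bound for all large $T$.
\end{theorem}

\begin{theorem}\label{t.lower}
Let $d\ge2$. There is $c(d,\p)>0$ such that, for almost every $\omega$, every $y\in\C$ and every coupling,
\[
\liminf_{T\to\infty}\,(\log T)^{-\alpha}\sup_{t\le T}|S_t-\bar B_t|\ge c\qquad\text{almost surely.}
\]
\end{theorem}

By Fatou's lemma the lower bound also holds in mean. The exponent comes from traps. Put $L=\log T$. Before time $T$, the walk meets a cavity of volume of order $L^{d/(d-1)}$ at the end of a pipe of length of order $L$. The escape time is the product $L^{2\alpha}$. Brownian motion needs a ball of radius $L^\alpha$ to imitate this.

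\subsection{Ingredients of the coupling}
\emph{Step 1: defects.} In a region of polylogarithmic size, homogenization fails at no more than $L$ places on each scale. This gives estimates on the cluster that hold everywhere in the range of the walk.

\emph{Step 2: slow paths.} We observe the walk through white noise. While the observation moves slowly, the conditional law of the walk is nearly the Gaussian law of the Kalman--Bucy filter. The conditional mean is then close to a martingale with almost linear bracket. We couple this martingale with Brownian motion by a dyadic scheme.

\emph{Step 3: fast paths.} Fast paths can have very different probabilities under the two laws. Shortening a fast path slightly raises its probability by an even larger factor. Strassen's theorem \cite{Str} turns this into a coupling over polylogarithmic times.

\emph{Step 4: the exact order.} For $d\ge3$ we observe at a resolution finer than $L^\alpha$, after replacing sojourns in traps by confined Brownian bridges.

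\emph{Step 5: gluing.} The dyadic scheme joins these couplings up to time $T$. The plane is critical: there, the ordinary fluctuations of the environment also contribute $L^{3/2}$ to our bound.

Several tools are borrowed. We use the exponential weights of Davies \cite{Dav}, logarithmic estimates in the manner of Nash and Moser, the dyadic martingale decomposition of Peligrad, Utev and Wu \cite{PUW}, and the variance argument of Kipnis and Varadhan \cite{KV}. Completing a bracket by a conditionally Gaussian vector is classical; see \cite{BO}. For martingale embeddings in Gaussian approximation, see \cite{EMZ}. The lower bound follows B\'artfai's principle of comparing rare stretches of the two paths.

\subsection{Outlook}
We do not remove the $\delta$ for $d=2$, so a correction in $\log\log T$ is not excluded there.

\subsection{Organization of the paper}
Section~\ref{s.pre} collects preliminaries, and Section~\ref{s.cluster} proves the estimates on the cluster. Section~\ref{s.glue} contains the dyadic scheme, and Section~\ref{s.filter} studies the noisy observation. Sections~\ref{s.window} and~\ref{s.global} construct the coupling. Section~\ref{s.lower} proves Theorem~\ref{t.lower}.

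\section{Preliminaries}\label{s.pre}

\subsection{Notation and conventions}
We rescale time so that $\bar\sigma=1$. The generator, semigroup and kernel of the walk are $\LL$, $P_t$ and $p_t$. The Gaussian kernel is $\bar p_t$, and $\gamma$ is Wiener measure. Sums, $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ refer to counting measure on $\C$. Let $\sum_{xy}$ be the sum over open edges, multiplied by the jump rate, and put
\begin{gather*}
\EE(f)=\sum_{xy}(f(x)-f(y))^2,\qquad \DD_g(f)=\sum_{xy}g(x)g(y)(f(x)-f(y))^2,\\
\Gamma(f)=\LL f^2-2f\LL f,\qquad A_tf=\frac1t\int_0^tP_uf\,du,\\
\mathsf m_t(y)=E_y(S_t-y),\qquad \mathsf c_t(y)=E_y(S_t-y)^{\otimes2}-t\,\Id .
\end{gather*}
For vector-valued $f$, $\Gamma(f)$ is the corresponding matrix.

Fix a large horizon $T$, and set
\begin{gather*}
L=\log T,\qquad R=L^\alpha,\qquad V=R^2/L=L^{\frac d{d-1}},\qquad Z=L^\kappa,\\
(b,r_0)=\begin{cases}(R/L,\ Z^{C_*}R),&d=2,\\ (R/L^{1+c_0},\ R/Z^{200}),&d\ge3.\end{cases}
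\end{gather*}
We choose $c_0$ small and $C_*$ large depending on $d$, and then $\kappa$ sufficiently small. An exponent in $Z^C$ depends only on $d$, and not on $C_*$. Thus we may use
\begin{equation}\label{e.slack}
Z^CbL\le r_0
\end{equation}
throughout. Finally, $K$ is a large constant, $t_2\asymp L^K$ is a power of two, and $t_3=t_2^{10}$.

We write $A\lesssim A'$ for $A\le L^{o(1)}A'$ with a deterministic $o(1)$. The symbol $O(\cdot)$ also hides such factors. A quantity is \emph{negligible} if it is eventually smaller than every power of $1/L$. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement is eventually less likely than every power of $1/T$.

Except in Lemma~\ref{l.sharp}, the properties of $\omega$ that we use hold w.o.p. We assume them simultaneously at all base points in $B(0,T^{10})$. If a construction requires a bound that holds only w.o.p., we stop the process when the bound is about to fail and continue with a Brownian motion. Polynomially many such changes alter the law by less than every power of $1/T$.

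\subsection{Known estimates}
We use the following results.
\begin{enumerate}
\item[(K1)] The Carne--Varopoulos bound \cite{Dav} gives
\[
P_x\Big(\sup_{u\le t}|S_u-x|\ge n\Big)\le C(1+t+n)^Ce^{-c\min(n^2/t,\,n)}.
\]
\item[(K2)] \cite[Theorem 1]{DG} For $\delta>0$ there is a random time $\mathcal T(y)$ with stretched exponential tails such that, for $x,y\in\C$ and $t\ge\max(\mathcal T(y),|x-y|)$,
\[
|p_t(y,x)-\theta^{-1}\bar p_t(x-y)|\le Ct^{-\frac{d+1}2+\delta}e^{-|x-y|^2/Ct}.
\]
\item[(K3)] \cite[Theorem 1]{Dar} There is a harmonic map $M(x)=x+\chi(x)$ on $\C$ such that $|\chi(x)-\chi(y)|/\log^{1/2}(2+|x-y|)$ has stretched exponential tails, uniformly in $x,y$. We normalize $\chi$ so that $|\chi(y)|\le(L+\log(2+|y|))^C$.
\item[(K4)] Each of the following fails with probability at most $Ce^{-cn}$ \cite{Gri,AP}.
(a) If $0$ is connected to distance $n$, then $0\in\C$.
(b) Some site of $B(0,n)$ is connected to distance $n$, and any two such sites of $B(0,2n)$ are connected inside $B(0,Cn)$.
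(c) For a given $y$ with $|y|=n$, if $0,y\in\C$, then their graph distance is at most $Cn$.
\item[(K5)] \cite[Proposition A.2]{BBHK}, \cite{Pete} With probability at least $1-Ce^{-cn}$, every finite connected $A\subset\C$ with $0\in A$ and $|A|\ge n^{d/(d-1)}$ has at least $c|A|^{1-1/d}$ open boundary edges.
\end{enumerate}

By (K4a) and Hoeffding's inequality, averages of $\one_\C-\theta$ at scale $\sqrt t$ are at most $t^{-1/2+\delta}$, outside an event of probability $Ce^{-t^c}$. Together with (K2), this shows that, outside such an event,
\begin{equation}\label{e.mom}
\text{the moments of }S_t-y\text{ of order }j\le4\text{ are Gaussian up to }Ct^{\frac{j-1}2+\delta}.
\end{equation}
The Markov property, reversibility and translation invariance give
\[
\mathbb E[\one_\C\mathsf c_{2t}]=2\mathbb E[\one_\C\mathsf c_t]-2\mathbb E[\one_\C\mathsf m_t^{\otimes2}].
\]
Divide by $2t$ and sum over the times $2^jt$. By \eqref{e.mom}, for every $\delta>0$,
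\begin{equation}\label{e.bias}
|\mathbb E[\one_\C\mathsf c_t]|\le C_\delta t^\delta .
\end{equation}

Grouping the two terms attached to each edge gives two elementary inequalities. For $\|\nabla\phi\|_\infty\le1$ and $u,g>0$,
\begin{align}
\langle w,e^\phi\LL(e^{-\phi}w)\rangle&\le-\EE(w)+\tfrac12\langle\Gamma(\phi),w^2\rangle+C\|\nabla\phi\|_\infty^4\|w\|^2,\label{e.davies}\\
\langle g^2,\LL u/u\rangle&\ge-\EE(g)+\DD_g(\log(u/g)).\label{e.log}
\end{align}

\subsection{Comparison of path measures}
We compare paths in the uniform norm, after translating them to start at $0$. A discontinuous path is identified with its linear interpolation at integer times. For our processes this costs $O(L)$, w.o.p.

Let $A^a$ be the closed $a$-neighbourhood of a set $A$ of paths. For finite measures, write $\nu\preceq_a\nu'$ if, uniformly over closed $A$, we have $\nu(A)\le\nu'(A^a)$ up to an error smaller than every power of $1/T$. By Strassen's theorem \cite{Str}, this means that, up to such an error in mass, a kernel moving paths by at most $a$ maps $\nu$ to a measure bounded by $\nu'$. For probability measures it gives a coupling with error at most $a$, w.o.p. If paths carry an extra coordinate $s$, neighbourhoods leave $s$ unchanged.

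\begin{lemma}\label{l.iso}
Let $\nu,\nu'$ be probability laws of a pair (path, $s$), with the same law of $s$. Suppose that under $\nu'$, given $s$, the path is Gaussian with variances at most $v$. If $\nu\preceq_a(1+\eta)\nu'$ and $\nu'\preceq_a(1+\eta)\nu$, then $\nu\preceq_{a'}\nu'$ with $a'=a+C_\eta\sqrt v$. Here $C_\eta\le C\eta$ for $\eta\le1$.
\end{lemma}

\begin{proof}
Split the values of $s$ according to whether $\nu'(A^a\mid s)\le1/(2+2\eta)$. Where this holds, Gaussian isoperimetry gives $(1+\eta)\nu'(A^a\mid s)\le\nu'(A^{a'}\mid s)$, and we use the first hypothesis. Elsewhere it gives $(1+\eta)\nu'((A^{a'})^c\mid s)\le\nu'((A^a)^c\mid s)$, and we apply the second hypothesis to $(A^a)^c$.
\end{proof}

\begin{lemma}\label{l.wait}
Suppose that $P(\Theta\le s)\ge ce^{-CR^2/s}$ for $s\le R^2$, and $P(\Theta>s)\le Ce^{-cs/R^2}$ for all $s$. The process that waits at $0$ until time $\Theta$, and then follows an independent Brownian motion, can be coupled with Brownian motion within $CR$.
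\end{lemma}

\begin{proof}
By scaling take $R=1$. No error terms occur in this proof.

Suppose first that $\Theta\le1$, and let $\nu$ be the law of the process on $[0,1]$. Replacing the wait by a Brownian motion conditioned to stay in the unit ball shows that $\nu\preceq_1C\gamma$.

For the converse, let $\tau$ be the minimum of $1$ and the exit time from a ball of large radius $a$. For dyadic $s\le1$, let $\pi_s$ be the supremum of $\gamma(A\mid\text{path up to }\tau)$ over initial pieces with $s/2<\tau\le s$. Require that $\Theta\le s/2$, and that the process stays in the unit ball for the duration of such a piece. This gives $\nu(A^{a+1})\ge ce^{-2C/s}\pi_s$. Since $\gamma(\tau\le s)\le Ce^{-ca^2/s}$ for $s<1$,
\[
\gamma(A)\le\sum_s\gamma(\tau\le s)\pi_s\le C\nu(A^{a+1}).
\]
Lemma~\ref{l.iso} now applies. After time $1$ we use equal increments.

In general, use this coupling on $\{\Theta\le1\}$. On the complement, replace the wait by a Brownian motion conditioned to stay in a large fixed ball. The resulting law has density $P(\Theta\le1)+\sum_kf_k$, where $f_k$ depends on the path up to time $k$ and $0\le f_k\le Ce^{-ck}$. Its conditional density on $[k,k+1]$ is therefore within a factor $1+Ce^{-ck}$ of $1$. Apply Lemma~\ref{l.iso} on each unit interval and add the errors.
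\end{proof}

A path is \emph{$u$-slow at scale $r$} if it oscillates by at most $ur$ on every time interval of length $r^2$. Let $r\ge r_0$, and consider a horizon polynomial in $L$. If a path is not $\frac12Z^7$-slow, we can shorten an offending increment by $r/Z$. The Cameron--Martin formula and a union bound over intervals give
\begin{equation}\label{e.gain}
\gamma|_{\{\text{not }\frac12Z^7\text{-slow}\}}\preceq_{r/Z}e^{-Z^5}\gamma .
\end{equation}

\section{Estimates on the cluster}\label{s.cluster}

Fix a ball $\RR$ of radius $L^{20K}$. Until Section~\ref{s.global}, starting points and centres lie within $L^{16K}$ of its centre, and radii are at most $L^{10K}$. The length $\ell=L^{o(1)}\ge\log^3L$ is fixed in Section~\ref{s.coord}.

\subsection{The exceptional set}

\begin{lemma}\label{l.ext}
There is a set $W\subset\Zd$ with $|W|\lesssim V$, whose projection on any line is covered by $O(L)$ unit intervals, such that the following hold.

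Every $f$ supported in $\C\cap\RR$ agrees on $\C\setminus W$ with a finitely supported $f'$ on $\Zd$ satisfying, for all finite $A\subset\Zd$,
\begin{equation}\label{e.sob}
\sum_{\Zd}|\nabla f'|^2\lesssim\EE(f),\qquad\sum_Af'^2\lesssim|A|^{2/d}\EE(f),\qquad\max f^2\lesssim L\EE(f).
\end{equation}
For $n\ge R/L^{c_0}$ and any $f$, there is a constant $\bar f$ with
\begin{equation}\label{e.poin}
\frac1{n^2}\sum_{B(x,n)\setminus W}(f-\bar f)^2+\frac1{R^2}\sum_{B(x,n)\cap W}(f-\bar f)^2\lesssim\sum_{B(x,1.1n)}\Gamma(f).
\end{equation}
A site of $\RR\setminus W$ that is connected to distance $\ell$ belongs to $\C$.
\end{lemma}

\begin{proof}
Let $\mathcal B$ be the set of sites of $4\RR$ at which (K4b) fails with $n=\ell$. This event has negligible probability and range $C\ell$. So w.o.p.\ it does not occur at $L$ well separated sites, and $|\mathcal B|\lesssim L$. For a small constant $c_1$, put
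\[
\mathcal I(z)=\sum_{y\in\mathcal B}(1+|z-y|)^{1-d},\qquad W=\{\mathcal I>c_1^2\},\qquad G=\{\mathcal I\le c_1\}.
\]
Always $\sum_A\mathcal I\le C|\mathcal B||A|^{1/d}$. If $A$ has at most one site in each of a family of parallel unit slabs, then $\sum_A\mathcal I\le C|\mathcal B|\log(2+|A|)$. These two bounds give the claims on the size of $W$.

For $z\notin\mathcal B$, choose $z^*\in B(z,\ell)$ connected to distance $\ell$, with $z^*=z$ if possible. Let $y,y'\in G\cap3\RR$,with $|y-y'|\le n\le L^3$. Join them by two straight lattice segments through a uniform point of $B(y,n)$. This path visits $z$ with probability at most
\[
C(1+|z-y|)^{1-d}+C(1+|z-y'|)^{1-d}.
\]
So it avoids $\mathcal B$ with probability at least $1/2$. In that case, consecutive sites $z^*$ along it are joined by short open paths. Taking $|y-y'|\asymp L^2$ and using (K4a), we get $y^*\in\C$. Averaging over the path gives
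\[
|f(y^*)-f(y'^*)|\le Cn(\mathcal Mk(y)+\mathcal Mk(y')),\qquad k(z)=\sum_{B(z,C\ell)}\Gamma(f)^{1/2},
\]
where $\mathcal M$ is the maximal operator over radii at most $Cn$.

The mean of $\mathcal I$ over a ball is at most $C$ times its value at the centre. Hence $G$ fills at least half of each ball centred outside $W$. Let $n(z)=\operatorname{dist}(z,W^c)\lesssim V^{1/d}\le L$. Define $f'(z)$ as the average of $f(y^*)$ over $y\in G$, with weights $(2n(z)+1-|y-z|)_+$. The normalized weights at neighbouring sites differ by at most $C(1+n(z))^{-d-1}$. Therefore $|\nabla f'|\le C\mathcal M\mathcal Mk$, with radii $O(L)$. The maximal inequality gives the first bound in \eqref{e.sob}, and also its local version.

The second bound is the Sobolev inequality on $\Zd$, with a logarithmic loss when $d=2$. By (K4c), each site of $\C\cap W$ is within graph distance $O(L)$ of $\C\setminus W$. This gives the third bound. For \eqref{e.poin}, use the lattice Poincar\'e inequality for $f'$ outside $W$. On $W$, use the same short paths, the bound $C\log n$ for resistances in a lattice ball, and $VL=R^2$.
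\end{proof}

In particular, components of $W$ have diameter $O(L)$, and $f(x)^2\lesssim\EE(f)$ for $x\notin W$.

\subsection{Leaving the traps}
Let $\tau_A$ be the exit time from $A$, and let $0\le\q\le Z^2/r_0^2$, with $\q=0$ when $d=2$. For $x\in\C\setminus W$, the Green function of $\RR$ satisfies $G(x,y)\le G(x,x)\lesssim1$. So killing at rate $\q\one_W$ has probability $O(\q V)\le L^{-1/2}$ before the walk leaves $\RR$.

For $\lambda>0$ put
\[
f(x)=-\log E_x\exp\Big(-\lambda^2\tau_A-\q\int_0^{\tau_A}\one_W(S_u)\,du\Big).
\]
Let $U$ be a union of components of $\{f>a\}$, with $a\ge0$. Sum the equation $e^f\LL e^{-f}=\lambda^2+\q\one_W$ over $U$. Interior edges contribute $2\cosh\nabla f-2$, and boundary edges contribute $e^{|\nabla f|}-1$. Hence
\begin{equation}\label{e.level}
\EE((f-a)\one_U)\le2\lambda^2|U|+2\q|W|.
\end{equation}

\begin{lemma}\label{l.sharp}
Let $d\ge3$. With $\mathbb P$-probability at least $1-T^{-2}$, for all our regions and starting points,
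\[
P_x(\tau_W\le s)\ge ce^{-CR^2/s}\quad(s\le R^2),\qquad E_xe^{4\lambda_*\tau_W}\le2,\quad\text{where }\lambda_*=c/R^2 .
\]
\end{lemma}

\begin{proof}
By (K5), with the stated probability the isoperimetric inequality holds for all connected sets of at least $C_1V$ sites. By (K4c), every graph ball of radius $CL$ has more than $C_1V$ sites, since $L^d/V$ is a positive power of $L$.

Take $A=W$ and $\q=0$. Let $U(a)$ be the component of $x$ in $\{f>a\}$, and put $a_j=\inf\{a\ge0:|U(a)|\le2^jC_1V\}$. There is a path of length $CL$ from $x$ to the complement of $U(a_0)$. So \eqref{e.level} gives $f(x)-a_0\le C\lambda\sqrt{VL}$. With $v=2^jC_1V$, the coarea formula and \eqref{e.level} give
\[
c(a_j-a_{j+1})v^{1-1/d}\le C\lambda v .
\]
Thus $a_0\le C\lambda|W|^{1/d}\le C\lambda R$, and $E_xe^{-\lambda^2\tau_W}\ge e^{-C\lambda R}$. The choice $\lambda=2CR/s$ proves the first claim. The Markov property at multiples of $R^2$ proves the second.
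\end{proof}

\begin{lemma}\label{l.heat}
Let $n\ge r_0$, $|x-y|\le n$ and $Zn\le s\le n^2$. Assume that $x,y\notin W$, or that $\q=0$ and $n\ge R$. With probability at least $\exp(-O(n^2/s))$, the walk from $x$ is at $y$ at time $s$, has not been killed, and has stayed within distance $O(n)$.
\end{lemma}

\begin{proof}
Let $1/n\le\lambda\le1$ and $|A|\le2n^d$. Let $a_j$ be the $2^j$-th largest value of $f$, and start from $2^j\asymp1+|W|$ with $2^j\ge4|W|$. By \eqref{e.level} and \eqref{e.sob}, $f(x)-a_j\lesssim1+\lambda\sqrt V$ if $x\notin W$, and $f(x)-a_j\lesssim\lambda R$ if $\q=0$. At all later levels, half of the sites lie outside $W$, so
\[
2^j(a_j-a_{j+1})^2\lesssim2^{2j/d}(\lambda^22^j+1).
\]
There are $O(1)$ levels, so $f(x)\lesssim\lambda n$.

Let $u=(\lambda^2+\q\one_W-\LL)^{-1}\one_x$, and take for $A$ the $\lceil n^d\rceil$ sites where $u$ is largest. The bound on $f$ gives $\sum_{A^c}u\ge e^{-O(\lambda n)}$. By (K1), $u(z)\le L^Ce^{-c\lambda|z-x|}$. Hence $u\ge e^{-O(\lambda n)}$ on $A$, and $A$ lies in a ball $B=B(x,n')$ with $n'\lesssim n$.

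Apply \eqref{e.log} with $g=e^{-|\cdot-x|/n'}$, and then \eqref{e.poin}. The mean square deviation of $\log u$ on $B\setminus W$ is $O(\lambda^2n^2)$. It follows that $u\ge e^{-O(\lambda n)}$ on two thirds of $B\setminus W$. The same holds for the function built from $y$, on a common ball. Multiplying the two functions and summing, the killed kernel satisfies
\[
\int_0^\infty te^{-\lambda^2t}p^\q_t(x,y)\,dt\ge e^{-O(\lambda n)}.
\]
Take $\lambda=L^{o(1)}n/s$ so large that times $t>s$ contribute at most half of this. Then $p_t^\q(x,y)\ge e^{-O(n^2/s)}$ for some $t\le s$. Cauchy--Schwarz and (K1) give $p^\q_{s-t}(y,y)\ge L^{-C}$. Finally, (K1) discards the paths that are not confined.
\end{proof}

\subsection{Almost harmonic coordinates}\label{s.coord}
For dyadic $1\le t\le L^{40K}$, call $(y,t)$ \emph{bad} if $y$ is connected to distance $\ell$ and the walk stopped at distance $\ell\sqrt t$ violates $|\mathsf m_t(y)|\le\ell$ or $|\mathsf c_t(y)|\le\ell\sqrt t$. By \eqref{e.mom} and a diagonal argument, we can choose $\ell=L^{o(1)}$ so that this local event has negligible probability. Define the $1$-Lipschitz function
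\[
\rho(x)=\max\Big\{1,\ \frac1{2\ell}\min\Big(L^{20K},\ \min_{(y,t)\text{ bad}}(\sqrt t+|x-y|)\Big)\Big\}.
\]
The count used for $\mathcal B$ shows that
\begin{equation}\label{e.count}
\{\rho\le s\}\cap2\RR\text{ is covered by }O(L)\text{ balls of radius }s .
\end{equation}

\begin{proposition}\label{p.coord}
There is $\Phi:\C\to\mathbb R^d$ with $|\Phi(x)-x|\lesssim1$ such that $h=\Gamma(\Phi)-\Id$ has the following properties. Let $w$ be supported in $\RR$, let $r\ge R/L^{c_0}$, and put $\ep=b/r$.
\begin{enumerate}
\item[(a)] If $|\Theta(x)-\Theta(y)|\le|x-y|(G(x)+G(y))$, then
\[
|\langle h,\Theta w^2\rangle|\lesssim\|\Theta\|_\infty\EE(w)^{1/2}\|w\|+\langle|\Theta|/\rho+G,\,w^2\rangle .
\]
\item[(b)] With $c_2=1/(4d^2)$,
\[
|\langle h,w^2\rangle|\lesssim L^{-c_2}(\|w\|^2+R^2\EE(w)),\qquad|\langle\LL\Phi,w^2\rangle|\lesssim L\EE(w)+\EE(w)^{1/2}\|w\one_W\|.
\]
\item[(c)] If $w$ is supported in a ball of radius $O(r)$, then
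\[
|\langle h,w\rangle|+r|\langle\LL\Phi,w\rangle|\lesssim\sqrt{\ep r^d}\,\big(r\EE(w)^{1/2}+\|w\|\big).
\]
\item[(d)] If $\varphi$ is supported in such a ball, and $|\nabla^j\varphi|\lesssim r^{-j}$ for each $j$, then
\[
\Big|\sum\varphi(\Phi)-\theta\int\varphi\Big|+|\langle h,\varphi(\Phi)\rangle|+r|\langle\LL\Phi,\varphi(\Phi)\rangle|\lesssim\ep r^d .
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Put $s^2=r/b$. We use the inequalities
\begin{equation}\label{e.num}
V\le\ep r^d,\qquad L^{4/d}\le br,\qquad L(s/r)^d\le\ep,\qquad L(s/r)^{d-2}\le b^2 .
\end{equation}
They improve as $r$ increases. At $r=R$ and $b=R/L$ they are equalities for $d=2$, and hold with a power of $L$ to spare for $d\ge3$. This determines $c_0$.

\emph{Step 1: a decomposition.} Suppose that $|f|\lesssim1$, and that $|A_tf|\lesssim t^{-\beta}$ wherever $1\le t<\rho^2$, for dyadic $t$. For $t\in2^{\mathbb Z}$ put $k_t=\one_{\{t<\rho^2\}}A_tf$. Telescoping gives
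\begin{equation}\label{e.dec}
f=\tfrac12\sum_t(1-P_t)k_t+k,\qquad k=\sum_t\big(\tfrac12(1+P_t)k_t-k_{2t}\big).
\end{equation}
We have $A_{2t}=\frac12(1+P_t)A_t$. So the term of index $t$ in $k$ vanishes for $t<1/2$. By (K1) it is negligible where $\rho\ge\ell\sqrt t$. Therefore $|k|\lesssim\rho^{-2\beta}$.

Apply this to $f=\LL x$, with $\beta=1$, and set $\Phi=x+\frac12\sum_ttA_tk_t$. Then $|\Phi-x|\lesssim1$ and $|\LL\Phi|\lesssim\rho^{-2}$. The martingale part of $\Phi(S)$ has covariance $t\,\Id+tA_th$. For $t<\rho^2$ it differs from $S_t-S_0$ by $O(1)$, outside an event of negligible probability. So \eqref{e.dec} also applies to $h$, with $\beta=1/2$.

\emph{Step 2: (a), (b) and (c).} We have
\[
\sum_{x,y}p_t(x,y)(w(x)-w(y))^2\le2t\EE(w),\qquad\sum_yp_t(x,y)|x-y|\lesssim\sqrt t .
\]
Inserting \eqref{e.dec} proves (a). The first bound in (b) follows by splitting at $\rho=L^{c_2}$ and using \eqref{e.count} and \eqref{e.sob}. Those two estimates also give, for a ball $B$ of radius $O(r)$,
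\[
\sum\rho^{-2}w'^2\lesssim L^{2/d}\EE(w),\qquad\sum_B\rho^{-2}\lesssim L^{2/d}r^{d-2}.
\]
Write $w^2=w'^2+(w^2-w'^2)$. The last term is supported in $W$, and summation by parts against $\LL\Phi$ gives the second bound in (b). In the same way,
\[
|\langle\LL\Phi,w\rangle|\lesssim(\sqrt V+L^{2/d}r^{d/2-1})\EE(w)^{1/2}.
\]
For $\langle h,w\rangle$, use \eqref{e.dec} and Cauchy--Schwarz. Now \eqref{e.num} gives (c).

\emph{Step 3: (d).} Take a dyadic $t\asymp s^2$. Replace $\one_\C$ by the event of connection to distance $\ell$. Replace $\one_\C\mathsf c_t/t$ by its stopped version, set to zero at bad points. The second field is $O(1/s)$, has range $O(s)$, and has mean $O(s^{-2})=O(\ep)$ by \eqref{e.bias}. By \eqref{e.num}, the modifications affect $O(\ep r^d)$ sites.

Apply Hoeffding's inequality to each Fourier mode of each cube of side $O(r)$. The fluctuations of the two averages are $O(\sqrt L\,r^{-d/2})$ and $O(\sqrt L\,s^{-1}(s/r)^{d/2})$, w.o.p. Both are $O(\ep)$. Expanding $\varphi$ in a Fourier series, we get the first bound in (d), and $\langle\varphi,\mathsf c_t/t\rangle=O(\ep r^d)$.

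It remains to compare $h$ with $\mathsf c_t/t$. We may discard $\{\rho\le\ell s\}$, and replace $\varphi(\Phi)$ by $\varphi$. Elsewhere, $|P_u\varphi-\varphi|\lesssim1/r+t/r^2\lesssim\ep$ for $u\le t$, so $h$ can be replaced by $A_th$. With $\phi=\Phi-x$,
\[
tA_th(y)=\mathsf c_t(y)+2\operatorname{sym}E_y[(S_t-y)\otimes(\phi(S_t)-\phi(y))]+O(1+st/\rho^2).
\]
After division by $t$, the last error has average $O(\ep+sL^{2/d}/r^2)=O(\ep)$. Reversibility and Taylor's formula give
\begin{multline}\label{e.cross}
\sum_y\varphi(y)E_y[(S_t-y)\otimes(\phi(S_t)-\phi(y))]\\
=-\sum\big\{2\varphi\,\mathsf m_t+(t\,\Id+\mathsf c_t)\nabla\varphi+O(s^3\|\nabla^2\varphi\|_\infty)\big\}\otimes\phi .
\end{multline}
This is $O(t\ep r^d)$, which proves the bound for $h$. Finally,
\[
\langle\LL\Phi,\varphi(\Phi)\rangle=-\tfrac12\sum\Gamma(\Phi)\nabla\varphi(\Phi)+O(r^{d-2}),
\]
and the first two bounds apply to $r\nabla\varphi$.
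\end{proof}

\section{Gluing of couplings}\label{s.glue}

\begin{definition}\label{d.block}
Let $\FF\subset\FF'$. An $\FF'$-measurable path $\xi$ on $[0,t]$, with $\xi(0)=0$, is a \emph{block} with label $\Lambda$, tail $n$ and error $E$ if the following hold. The label is an $\FF'$-measurable symmetric matrix with $|\Lambda|\le t/100$. On an extension of the probability space there are $U$ and $\beta$ such that:
\begin{itemize}
\item given $\FF'$, the vector $U$ has law $N(0,nt\,\Id-\Lambda)$;
\item $\beta$ is a Brownian motion on $[0,(n+1)t]$, independent of $\FF$;
\item $\beta((n+1)t)=\xi(t)+U$, and $\sup_{[0,t]}|\xi-\beta|\le E$ w.o.p.
\end{itemize}
\end{definition}

The tail can always be increased. We repeatedly use the following \emph{completion principle}. Let $N$ be a continuous martingale with $N_0=0$ and $\langle N\rangle_t\le\Sigma$, where $\Sigma$ is deterministic. Adding to $N_t$ a conditionally Gaussian vector of covariance $\Sigma-\langle N\rangle_t$ gives an $N(0,\Sigma)$ vector, independent of the initial $\sigma$-field. This is seen from the exponential martingale.

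\begin{lemma}\label{l.complete}
Let $N=I+D$ on $[0,t]$, where $I$ is a Brownian motion and $D$ is a continuous martingale with $D_0=0$ and $|D|\le B$. Suppose $1\le B\le\sqrt{t/L}/Z$. Then $N$ is a block with label $\langle N\rangle_t-t\,\Id$, tail $3$ and error $O(BL)$.
\end{lemma}

\begin{proof}
W.o.p., $\operatorname{tr}\langle D\rangle_t\le q:=B^2L\log L$. Put $\vartheta=4q/t$. Consider the vector martingale consisting of the $t$ unit increments of $I$, together with $D$. By the Kunita--Watanabe inequality, its bracket is bounded by the diagonal matrix with entries $1+\vartheta$ for the increments and $(3-\vartheta)t$ for $D$. Complete it to this matrix, and let $U$ be the sum of all the added vectors.

Split each completed increment into independent Gaussian vectors of variances $1$ and $\vartheta$. Use the first ones as the increments of $\beta$ on $[0,t]$, and put everything else into its last increment. The vectors added to the unit increments have total variance $\vartheta t$ for each partial sum, or less. So do the parts split off. The error is therefore $O(B+\sqrt{qL})$.
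\end{proof}

\begin{lemma}\label{l.glue}
Let $N$ be the concatenation of $J\le T$ successive blocks of length $t$, bounded tail $n\ge3$ and error $E$. Let $B\le\sqrt{t/L}/Z$. For a union $\mathsf I$ of consecutive blocks, write $\Lambda_{\mathsf I}$ for the sum of their labels.
\begin{enumerate}
\item[(i)] Suppose $J\le L^{CK}$, and $|\Lambda_{\mathsf I}|\lesssim B\sqrt{L|\mathsf I|}$ w.o.p. Then $N$ is itself a block, with bounded tail, label $\sum_j\Lambda_j$ and error $CE+O(BL)$.
\item[(ii)] Suppose $E+BL^3\le\sqrt t$, and each $\Lambda_{\mathsf I}$ is subgaussian with norm $O(B\sqrt{|\mathsf I|})$, conditionally on the past of $\mathsf I$. Then $N$ can be coupled with a Brownian motion within $CE+O(BL)$, w.o.p.
\end{enumerate}
\end{lemma}

\begin{proof}
Rescale so that $t=1$, and keep the letters $B,E$ for the rescaled lengths.

We use one Gaussian fact. Take two lists of boundedly many independent Gaussian vectors, whose covariances are comparable to $\Id$, differ by at most $\eta$, and have the same sum. One list can be mapped to the other by a linear map that preserves the sum and is within $C\eta$ of the identity. Indeed, subtract the regression on the sum, and then change the covariance on the subspace of sum zero. For Brownian pieces, we also rescale the bridges.

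\emph{Delay.} We couple $N$ with a process $N'$ which, on $[j+n,j+n+1]$, is a Brownian motion with the previously determined covariance $\Id+\Lambda_j$. On $[0,n+1]$ it is standard.

Before stage $j$ we hold a standard Brownian path $\beta$ on $[0,n+1]$, independent of $\FF_{j-1}$, with
\[
N(j-1)+\beta(n+1)=N'(j+n).
\]
Sample block $j$, its new information and $U$ from their conditional law given $\FF_{j-1}$, $\beta|_{[0,1]}$ and $\beta(n+1)$. Then sample the next piece of $N'$. Given $\FF_j$, the vector $U$ and the increment of this piece have total covariance $(n+1)\Id$. By the Gaussian fact, they yield the next $\beta$; we keep the old bridge on $[1,n+1]$.

Stage $j$ changes the current path only on $[j-1,j+n+1]$. The change is at most $E$ plus $C|\Lambda_j|$ times the local oscillation. So each time is affected by boundedly many stages.

\emph{Doubling.} Two consecutive pieces of $N'$ form a block with tail $1$, whose label is the sum of theirs. To see this, apply the Gaussian fact twice, each time moving a covariance defect into the tail. Now repeat the delay step for these blocks, and iterate. At level $k$, the changes at time $u$ are at most
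\begin{equation}\label{e.levelk}
C2^{-k}\sum_{\mathsf I}|\Lambda_{\mathsf I}|\operatorname{osc}_k(u).
\end{equation}
Here $\operatorname{osc}_k(u)$ is the oscillation of the current Gaussian paths within distance $C2^k$ of $u$. The sum has boundedly many terms. The accumulated delay is at least $2^{k+1}$, so these intervals lie in $[u-C2^k,u-2^k+C]$. After $C\log(2+J)$ levels, all labels have moved beyond time $J$, and we have a Brownian motion $\beta$ on $[0,J]$.

W.o.p., $\operatorname{osc}_k\lesssim\sqrt{2^kL}$. So each level contributes $O(BL)$.

For (i), first append $J$ Gaussian blocks with labels $-J^{-1}\sum_j\Lambda_j$, and then Brownian blocks. At level $1$, all nonzero labels have index at least $3$. Each later level sends the index $j$ to $\lceil(j+2)/2\rceil$. After $\log_2J+C$ levels they all lie in block $3$, and cancel. The output is then a Brownian motion that equals $N$ after time $CJ$. This proves (i).

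For (ii), the preceding bound shows that all the paths are within $C$ of $\beta$. So we may replace $\operatorname{osc}_k$ by $C$ plus the oscillation of $\beta$. As $k$ varies, the intervals in \eqref{e.levelk} have bounded overlap. Conditional subgaussianity therefore gives, w.o.p.,
\[
\sum_k2^{-k}\sum_{\mathsf I}|\Lambda_{\mathsf I}|^2\lesssim B^2L .
\]
By Hardy's inequality, $(\sum_k2^{-k}\operatorname{osc}_k^2)^{1/2}$ is a $C$-Lipschitz function of $\beta$ in the Cameron--Martin norm. Its mean is at most $C\sqrt L$, so it is $O(\sqrt L)$ w.o.p. Cauchy--Schwarz in \eqref{e.levelk} completes the proof.
\end{proof}

\section{The walk observed through noise}\label{s.filter}

\subsection{The observed process}
We work at a resolution $r$, with $m=r^{-2}$ and $\ep=b/r$, in one of two settings.

In the \emph{plain} setting, $ZR\le r\le L^{6K}$, $\q=0$ and $X=\Phi(S)$. All restrictions below on starting or ending outside $W$ are void in this setting.

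In the \emph{masked} setting, $d\ge3$, $r=r_0$, $\q=Z^2m$, and the walk starts outside $W$. It receives marks at rate $\q\one_W$. A mark starts an \emph{episode}, which lasts until the walk leaves $W$; marks during an episode are ignored. Outside episodes, $X=\Phi(S)$. During an episode, $X$ is an independent Brownian bridge between the two end values, conditioned to stay within $C_1R$ of its chord. For large $C_1$ and duration $D$, the conditioning event has probability at least $ce^{-\lambda_*D}$. Always $|X-S|\le CR$.

For a continuous, piecewise $C^1$ path $\cc$, put $z=(X-\cc)/r$ and
\[
\WW_t=\exp\Big(\int_0^t\dot\cc\cdot dX-\frac12\int_0^t|\dot\cc|^2-\frac m2\int_0^t(|z|^2-d)\Big).
\]
Let $v_t(y)=E[\WW_t;\ S_t=y,\text{ no episode in progress}]$. On $\C$, we write $z=(\Phi-\cc_t)/r$. Then
\[
\partial_tv=\mathsf Kv+\mathsf j,\qquad\mathsf K=e^{\dot\cc\cdot\Phi}\LL e^{-\dot\cc\cdot\Phi}-\tfrac12|\dot\cc|^2-\tfrac m2(|z|^2-d)-\q\one_W,
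\]
where $\mathsf j\ge0$ is the mass returning from episodes. Put
\begin{gather*}
H=-\LL+\q\one_W+\tfrac m2(|z|^2-d),\\
\|w\|_*^2=r^2\EE(w)+r^2\q\|w\one_W\|^2+\|(1+|z|)w\|^2 .
\end{gather*}
In both settings, $\|w\one_W\|\lesssim\|w\|_*/Z$.

Let $\mathcal S$ denote functions on $\mathbb R^d$ all of whose derivatives are $O(e^{-|z|/L^{o(1)}})$, and put $[\varphi]=\theta^{-1/2}r^{-d/2}\varphi(z)$. Let $\bar H=\frac12(-\Delta+|z|^2-d)$, with normalized ground state $g_0\propto e^{-|z|^2/2}$. Let $g=[g_0]/\|[g_0]\|$. We decompose functions as
\[
v=ag+w,\quad w\perp g,\qquad\text{and put}\quad\mathcal N^2=\|w\|_*^2+\ep a^2 .
\]

Call $f$ a \emph{residual} if $|\langle f,[\varphi]\rangle|\lesssim\ep$ for $\varphi\in\mathcal S$, and $|\langle f,w\rangle|\lesssim\sqrt\ep\|w\|_*$ for all $w$. By Proposition~\ref{p.coord} and \eqref{e.num}, the functions $h[\varphi]$, $r(\LL\Phi)[\varphi]$ and $r^2\q\one_W[\varphi]$ are residuals, up to a factor $Z^2$. So is any function of norm $O(\ep)$. By Taylor's formula, $r^2Hg$ is therefore $Z^2$ times a residual. When $|\dot\cc|\le Z^{10}/r$, it also gives
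\begin{equation}\label{e.res}
r^2(\mathsf K-\partial_t)[\varphi],\ \ r^2(\mathsf K^*+\partial_t)[\varphi]\ =\ -[\bar H\varphi]+Z^C(\text{residual}).
\end{equation}
By Proposition~\ref{p.coord}(d), the same holds for $g$, with zero in place of $[\bar H\varphi]$.

\begin{lemma}\label{l.gap}
There is $\gap\gtrsim1$ such that $r^2\langle w,Hw\rangle\ge2\gap\|w\|_*^2$ for $w\perp g$. If $|\dot\cc|\le Z^{10}/r$, then $r^2\langle w,\mathsf Kw\rangle\le-\gap\|w\|_*^2$.
\end{lemma}

\begin{proof}
Let $\|w\|=1$. We may assume $r^2\langle w,Hw\rangle\le1$, so that $\|w\|_*\le C$. Cut $w$ off smoothly at $|z|\asymp Z^{1/4}$, obtaining $\tilde w$. The IMS localization formula and the ground state representation give
\[
r^2\langle w,Hw\rangle\ge r^2\DD_g(\tilde w/g)+\langle\tilde w^2,\ rz\cdot\LL\Phi-\tfrac12h:(z^{\otimes2}-\Id)\rangle-Z^{-c}.
\]
By Proposition~\ref{p.coord}(b) and polarization, the middle term is at most $Z^{-c}$ in size.

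For a large constant $C$, all but a small fraction of the mass of $w$ and $g$ lies in $\{|z|\le C\}\setminus W$. As $w\perp g$, the sum of $(w-ag)^2$ over this set is at least $1/2$, for every $a$. Now \eqref{e.poin} gives $r^2\DD_g(\tilde w/g)\gtrsim1$. The second claim follows from \eqref{e.davies} and Proposition~\ref{p.coord}(b).
\end{proof}

We next bound $\mathsf j$. Consider an episode with duration $D$ and displacement $\Delta$, and let $\bar\lambda$ be the mean of $\dot\cc$ over it. Let $\mathsf w$ be the expected factor that it contributes to $\WW$. Drop the conditioning and use the Cameron--Martin formula. Bounding the potential from below, or using Mehler's formula, gives
\begin{equation}\label{e.weight}
\mathsf w\le Ce^{\lambda_*D+dmD/2+\bar\lambda\cdot\Delta-|\bar\lambda|^2D/2},\qquad\mathsf w\le Ce^{\lambda_*D}(D/r^2)^{d/2}\quad\text{if }D\ge r^2 .
\end{equation}
Since $|\Delta|\lesssim L$, we get $\mathsf w\le Z^Ce^{2\lambda_*D}$ whenever $|\dot\cc|\le Z^{10}/r$. The same argument gives this bound for an unfinished episode.

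More generally, let $0\le\vartheta\le\lambda_*$, and suppose that the weights are bounded by a function $\bar{\mathsf w}(D,\Delta)$ with $E_y[e^{\vartheta D}\bar{\mathsf w}]\le Z^C$ for all $y\in W$. Young's convolution inequality and Cauchy--Schwarz over $W$ give
\[
\int_0^te^{\vartheta s}\|\mathsf j\|_1^2\,ds\le Z^C\q^2V\int_0^te^{\vartheta s}\|v\one_W\|^2\,ds .
\]
Recall that $\q V\le Z^C/L$, and that $\mathsf j$ is supported outside $W$. Therefore
\begin{equation}\label{e.source}
\int_0^te^{\vartheta s}\|\mathsf j\|_1^2\,ds\le L^{-1/2}m\int_0^te^{\vartheta s}\mathcal N^2\,ds,\qquad\sup_{\operatorname{supp}\mathsf j}(|w|+|a|g)\lesssim\sqrt m\,\mathcal N .
\end{equation}
For the second bound we used \eqref{e.sob} and $r^{-d}\le m\ep$, which holds as $d\ge3$.

\subsection{Lower and upper bounds}

\begin{lemma}\label{l.LB}
Let $|\cc_0-X_0|\le\Theta r$ and $|\dot\cc|\le\lambda_1$, with $1\le\Theta\le Z^{10}$ and $1/r\le\lambda_1\le Z^{-12}$. Let $r^2\le t\le2t_3$. Let $G$ be the event that there is no mark, $S_t\notin W$, and $|z|\lesssim\Theta$ at all integer times. Then
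\[
\log E[\WW_tg(S_t);G]\ge-O(\Theta^2r\lambda_1)-Z^C\ep\int_0^t(m+|\dot\cc|^2).
\]
\end{lemma}

\begin{proof}
Discard the marked paths, so that $\mathsf j=0$. Put $s=r/\lambda_1$. Multiply $\WW$ by $e^{-L^{C'}}$, with $C'$ very large, if the walk violates the confinement of Lemma~\ref{l.heat} before time $s$, with $n\asymp\Theta r$. Do the same at each later integer time when $|z|>\ell$. By \eqref{e.davies}, the unpenalized solution has norm at most $\exp O(\int m+|\dot\cc|^2)$. So penalized paths contribute nothing significant to the final bound.

Put $\phi=\log(v/g)$. Following a geodesic and using (K4c), we see that $|\phi|$ is bounded by a polynomial in $L$ and $|z|$. Thus sites with $|z|>\ell$, and the later penalties, have a negligible effect on $\langle g^2,\phi\rangle$.

For an event $G'\subset\{S_s=y\}$, Cauchy--Schwarz and \eqref{e.davies} give
\[
P(G')^2\le E[e^{\int\dot\cc\cdot dX};G']\,e^{O(\lambda_1^2s)}.
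\]
With Lemma~\ref{l.heat}, this shows $\phi_s(y)\ge-O(\Theta^2r\lambda_1)$ for $|z|\le\ell$ and $y\notin W$. For $y\in W$ in the masked setting, use reversibility and first leave $W$ by Lemma~\ref{l.sharp}. This loses a factor $Z^C$ in the exponent, on a set of $g^2$-mass $O(\ep)$. Hence $\langle g^2,\phi_s\rangle\ge-O(\Theta^2r\lambda_1)$.

For later times, write $\lambda=\dot\cc$. By \eqref{e.log},
\[
\partial_t\langle g^2,\phi\rangle\ge-\langle g,Hg\rangle-\tfrac12|\lambda|^2+\DD_g(\phi-\lambda\cdot\Phi)+2\langle g\dot g,\phi\rangle .
\]
Proposition~\ref{p.coord}(d) gives $\DD_g(\lambda\cdot\Phi)=\frac12|\lambda|^2+O(\ep|\lambda|^2)$. The terms linear in $\phi$ do not change when a constant $\bar\phi$ is subtracted. After summation by parts and Taylor's formula, they equal
\[
\frac{2}r\big\langle g^2(\phi-\bar\phi),\ \lambda\cdot\big(r\LL\Phi-hz+O(\ep(1+|z|)^2)\big)\big\rangle,
\]
up to a negligible error.

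Apply \eqref{e.poin} on the balls $\{|z|\le j\}$, $j\le\ell$. The factor $e^{1.3j^2}$ lost in passing to $\DD_g$ is offset by the weight $g^4$. For a suitable $\bar\phi$, this gives
\[
r^d\sum_{|z|\le\ell}g^4(1+|z|)^6(\phi-\bar\phi)^2\lesssim(r^2+R^2)\DD_g(\phi).
\]
By Proposition~\ref{p.coord}(c), the linear terms are at most $Z^C|\lambda|\sqrt{\ep\DD_g(\phi)}$ in size. Hence
\[
\partial_t\langle g^2,\phi\rangle\ge-Z^C\ep(m+|\lambda|^2).
\]
By the norm bound in the first paragraph, removing $W$ from the final sum costs no more than the stated error. Jensen's inequality concludes the proof.
\end{proof}

\begin{lemma}\label{l.UB}
Let $r=r_0$ and $\dot\cc=\dot p+\lambda$, where $|\lambda|\le Z^3/r$ and $p$ is piecewise linear with $|\dot p|\le1/Z$. Let $\operatorname{TV}$ be $|\dot p(0)|$ plus the total variation of $\dot p$. If we keep only the paths that stay in $\RR$, then
\[
\log\|v_t\|\lesssim Z^3L\operatorname{TV}+\int_0^t|\dot p|^3+Z^C\ep mt .
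\]
\end{lemma}

\begin{proof}
Keep a reference slope $q$, and reset it to $\dot p$ whenever $|\dot p-q|>|q|/Z$. The sum of all the values of $|q|$ is at most $CZ\operatorname{TV}$.

If $|q|\le Z^5/r$, put $\Psi=0$. Otherwise put $e=q/|q|$ and $\Psi=|q|\psi(e\cdot\Phi)$, where
\[
\psi'=\min(1,Z/\rho_1),\qquad\rho_1(u)=\min_{x\in\RR}\big(\rho(x)+|e\cdot\Phi(x)-u|\big).
\]
In the last minimum, $\rho$ is replaced by $1$ on $W$. The function $\log\psi'$ is $1/Z$-Lipschitz. By \eqref{e.count} and Lemma~\ref{l.ext}, we can arrange that $|\Psi|\lesssim ZL|q|$ on $\RR$. We estimate $\tilde v=e^{-\Psi}v$, and decompose it as $ag+w$.

When $\Psi=0$, Lemma~\ref{l.gap} and \eqref{e.res} give
\[
\langle\tilde v,\mathsf K\tilde v\rangle\le-\tfrac\gap2m\|w\|_*^2+Z^C\ep m\|\tilde v\|^2 .
\]
Otherwise put $\xi=\dot\cc-\psi'q$. In \eqref{e.davies} we have
\[
\Gamma(\dot\cc\cdot\Phi-\Psi)-|\dot\cc|^2\le\xi\cdot h\xi-\tfrac13|q|^2\psi' .
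\]
Apply Proposition~\ref{p.coord}(a) with $\Theta=\xi^{\otimes2}$. We can take $G\lesssim|q|^2\psi'/Z$. Also $|\xi|^2/\rho\lesssim|q|^2\psi'/Z$, because $|\xi|\le2|q|/Z$ wherever $\psi'=1$. The negative term absorbs both. We are left with
\[
-\langle\tilde v,H\tilde v\rangle+O\big(|q|^2\EE(\tilde v)^{1/2}\|\tilde v\|+|q|^4\|\tilde v\|^2\big)\le-\tfrac\gap2m\|w\|_*^2+O(|q|^3+Z^C\ep m)\|\tilde v\|^2 .
\]

Divide $\tilde v$ by the exponential of the integrated growth rate. At time $0$, and at each reset from $q$ to $q'$, divide it also by $\exp(Z^2L(|q|+|q'|))$. This pays for the change of $\Psi$.

It remains to absorb $\mathsf j$. Consider an episode that contains a reset, or on which $\Psi=0$. By \eqref{e.weight}, its new weight is at most $Z^Ce^{2\lambda_*D}$. On any other episode, $\Psi$ changes by exactly $q\cdot\Delta$, because $\psi'=1$ across $W$. Its new weight is at most
\[
C\exp\big(2|q||\Delta|/Z-|q|^2D/4\big)\le C\exp\big(C\min(|\Delta|^2/D,|\Delta|)/Z\big).
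\]
By (K1) this has bounded expectation. So \eqref{e.source} applies with $\vartheta=0$. The dissipation $m\|w\|_*^2$ and the rate $Z^C\ep m$ absorb $\int\langle\mathsf j,\tilde v\rangle$, and the rescaled norm is nonincreasing from its initial value.
\end{proof}

\subsection{The filter}
Let $\mathsf B$ be an independent Brownian motion. Define the \emph{follower} $F$ by
\[
dF=m(X-F)\,dt+d\mathsf B,\qquad F_0=X_0,
\]
and let $(\GG_t)$ be its filtration. If $X$ and $\mathsf B$ are $u$-slow, then $|F-X|\le Cur$.

Given $F$, solve $\dot\cc=m(\cc-F)$ backward from time $t$. Girsanov's theorem and integration by parts show that, given $X$, the density of $F$ with respect to Wiener measure is
\begin{equation}\label{e.like}
\WW_t\exp\Big(-\Big[\dot\cc\cdot(X-\cc)+\frac{|\dot\cc|^2}{2m}\Big]_0^t\Big).
\end{equation}
For the terminal value $\cc_t=F_t$, this equals $\WW_te^{-|\dot\cc_0|^2/2m}$. If $F$ is $u$-slow, then in this case $|\cc-F|\le Cur$ and $|\dot\cc|\le Cu/r$.

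Put $t_*=Z^{40}r^2$. In the masked setting, we condition on the absence of marks during $[0,t_*]$, and call this the \emph{conditioned} process.

\begin{proposition}\label{p.filter}
Let $t_*\le t\le2t_3$, and suppose that $F$ is $Z^9$-slow on $[0,t]$. Put $z=(X_t-F_t)/r$. Conditionally on $\GG_t$:
\begin{enumerate}
\item[(i)] $|Ez|+|Ez^{\otimes2}-\Id|\le Z^C\ep$, and $Ee^{|z|/2d}\le C$;
\item[(ii)] in the masked setting, $P(S_t\in W)+E[e^{\lambda_*D};\text{an episode is in progress}]\le Z^C\ep$, where $D$ is the full duration of that episode;
\item[(iii)] outside an event of negligible probability, $|S_j-F_j|\le C(Z^{100}r+R)$ for all integers $j\le t$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: stability.} Take any $\cc$ as above with $|\dot\cc|\le Z^{10}/r$. By \eqref{e.res} and Lemma~\ref{l.gap},
\begin{equation}\label{e.ode}
\begin{aligned}
\partial_t\|w\|^2&\le-\gap m\|w\|_*^2+Z^C\ep ma^2+2\langle\mathsf j,w\rangle,\\
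|\dot a|&\le Z^Cm\sqrt\ep\,\mathcal N+|\langle\mathsf j,g\rangle|.
\end{aligned}
\end{equation}
Before $t_*$ there is no source. As long as $\|w\|\ge a$, the norm $\|v\|$ decays at rate at least $c\gap m$. On the other hand, Lemma~\ref{l.LB} gives $a\ge e^{-O(Z^{30})}$ on $[r^2,t_*]$. So $\|w\|\le a$ at some time $t_0\le Z^{31}r^2$.

Let $\vartheta=\gap m/8$ when there is no source, and $\vartheta=\lambda_*$ otherwise. Suppose that, so far, $\log a$ varies by at most $1/8$ over each time interval of length $1/\vartheta$. Integrate the first line of \eqref{e.ode} against $e^{\vartheta s}$, and use \eqref{e.source}. This gives
\[
\|w_u\|^2+m\int_{t_0}^ue^{-\vartheta(u-s)}\|w_s\|_*^2\,ds\lesssim e^{-\vartheta(u-t_0)}\|w_{t_0}\|^2+Z^C\ep a_u^2 .
\]
The second line of \eqref{e.ode} then improves $1/8$ to $Z^C\sqrt\ep$. So the supposition persists. Apply this on $[t_0,t_*]$, and again from $t_*$. For $u\ge t_*/2$ we get
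\begin{equation}\label{e.cone}
\|w_u\|^2+m\int_{u-r^2}^u\|w_s\|_*^2\,ds\le Z^C\ep a_u^2 .
\end{equation}
This argument does not use positivity of $v$.

\emph{Step 2: moments.} Take $\cc_t=F_t$. Moving this terminal value by $\pm re_i$ multiplies $v_t$ by a constant times $e^{\pm z_i}$, by \eqref{e.like}. The modified solution also satisfies \eqref{e.cone}, so its norm is at most twice its component along its own $g$. Hence
\begin{equation}\label{e.tails}
\|e^{|z|/d}v_t\|\le C\|v_t\|.
\end{equation}
The same holds at earlier times $u\ge t_*$.

Let $\varphi\in\mathcal S$ be orthogonal to $g_0$. By Mehler's formula, $e^{-u\bar H}\varphi$ stays in $\mathcal S$, and is negligible at $u=\ell$. Differentiate $\langle[e^{-m(t-s)\bar H}\varphi],v_s\rangle$ on $[t-\ell r^2,t]$. By \eqref{e.res}, \eqref{e.source} and \eqref{e.cone}, we get $|\langle[\varphi],v_t\rangle|\le Z^C\ep a_t$. Take for $\varphi$ truncated polynomials minus multiples of $g_0$, and use \eqref{e.tails}. This proves (i) for the mass outside episodes, which has total size comparable to $r^{d/2}a_t$.

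By \eqref{e.weight}, the mass in episodes, weighted by $e^{\lambda_*D}$, is at most
\[
Z^C\q\sqrt V\int_{t_*}^te^{-\lambda_*(t-s)}\|v_s\one_W\|\,ds\le Z^C\sqrt{V\ep}\,a_t\le Z^C\ep r^{d/2}a_t .
\]
The same bound holds for $\sum_Wv_t$. Using the other terminal values, it also holds with the weights $e^{\pm z_i}$. This completes (i) and (ii).

\emph{Step 3: the whole trajectory.} It suffices to treat separately each of the following polynomially many events:
\begin{itemize}
\item the walk moves by $Z^{99}r$ before time $t_*$;
\item at an integer time $u\ge t_*$, outside episodes, $|z|\ge Z$;
\item during an episode starting in $[u,u+1]$, the distance $|S-F|$ exceeds $3C_1R$.
\end{itemize}
Let $v'$ be the part of $v$ coming from one of them. It solves the same equation, and is created by an initial mass or a source of size $e^{-cZ}a_u$.

For the first event, with $u=t_*$, this follows from Cauchy--Schwarz, \eqref{e.davies} and (K1), which give $\|v'\|\le e^{-Z^{150}}$. For the second it follows from \eqref{e.tails}. In the third, either the episode starts where $|z|\ge Z$, or it contains a stretch of length $r^2$ on which $|z|\ge Z$. In the latter case Mehler's bound gains a factor $e^{-cZ^2}$.

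Suppose that $\beta:=a'_s/a_s\ge e^{-cZ/2}$ at some time $s$. Then $v-v'/\beta$ is obtained from $v$ by adding a negligible mass or source at time $u$, the source decaying as in \eqref{e.source}. Step~1 applies to it, so its component along $g$ stays positive. But this component vanishes at time $s$. Hence $a'_s\le e^{-cZ/2}a_s$ for all $s$. Since $0\le v'\le v$, the bound \eqref{e.tails} shows that $v'$ is negligible relative to $v$, in $\ell^1$ and in $\ell^2$. The last estimate of Step~2 then shows the same for its mass in episodes.
\end{proof}

\section{Coupling in a polylogarithmic horizon}\label{s.window}

At resolution $r_0$ we use the plain setting for $d=2$ and the masked setting for $d\ge3$. Let $\mu_x$ be the law of $X$ from $x$, without conditioning. Put
\[
E_0=Z^{100}r_0+R,\qquad t_1\asymp Z^2LE_0^2,
\]
where $t_1$ is a power of two. By \eqref{e.slack}, $Z^C\ep mt_1\le1$.

\subsection{A crude comparison}

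\begin{proposition}\label{p.crude}
Let $r=r_0$ and $a=Z^6r$. For paths on $[0,t]$, with $t\le2t_1$ an integer in the first estimate and $t=t_1$ in the second,
\[
\mu_x|_{\{S_t\notin W\}}\preceq_ae^Z\gamma,\qquad\gamma\preceq_ae^{Z^4}\mu_x|_{\{\text{no mark},\ S_t\notin W\}}.
\]
\end{proposition}

\begin{proof}
In the first estimate we may extend the path to length $2t_1$ without marks, at the cost of a factor $2$. We may also restrict to paths with $|x(u)-x(u')|\lesssim\sqrt{L|u-u'|}+L$, which holds w.o.p.\ for both processes.

For a dyadic interval $I$ with $|I|\ge2$, let $x_I$ be the value of the path at the midpoint, minus the average of its end values. Under $\gamma$ these coefficients are independent, with law $N(0,\frac{|I|}4\Id)$. If $|x_I|>Zr\max(1,|I|/r^2)$, let $p_I$ be $x_I$ rounded to $\Zd$. Otherwise let $p_I=0$. The \emph{pattern} $p$ is the sum of the corresponding tent functions.

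Put $\mathsf V(p)=\sum|p_I|/|I|$. Then $\operatorname{TV}\le C\mathsf V(p)$. Our restriction gives $|p_I|^2\lesssim L|I|$, and hence
\[
|\dot p|\lesssim L/r,\qquad\int|\dot p|^3\lesssim L\mathsf V(p),\qquad\int|\dot p|^2\lesssim Lr\mathsf V(p).
\]
Let $p'_I=(1-Z^5r/|p_I|)_+p_I$. The same bounds hold for $p'$, and $|p-p'|\lesssim Z^5r$. The saving in energy satisfies
\[
\mathsf G:=\tfrac12\int|\dot p|^2-\tfrac12\int|\dot p'|^2\ge c\big(Zr\mathsf V(p)+Z^5r\mathsf V(p')\big).
\]
Each nonzero $p_I$ contributes at least $cZ^2$ to $\mathsf G$. Therefore $\sum_pe^{-\mathsf G/2}\le2$.

Let $A_p$ be the set of paths in $A$ with pattern $p$, and put $A^\circ=A_p-p$. Its elements are $O(Z)$-slow, and have bounded coefficients wherever $p_I\ne0$. Let $\mu^p$ be the law of $X-p$, weighted by $\exp(\int\dot p\cdot dX-\frac12\int|\dot p|^2)$. Apply \eqref{e.like} to the follower of $X-p$. The weight and $\WW$ combine into $\WW$ for the path $p+\cc$.

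For the first estimate, the follower stays within $O(Zr)$ of $X-p$ with probability at least $1/2$. Lemma~\ref{l.UB} bounds its density. With $A'=(A^\circ)^{Z^2r}$, we get
\[
\mu_x(A_p,\,S_t\notin W)\le\exp\Big(-\tfrac12\int|\dot p|^2+O(1+Z^3L\mathsf V(p))\Big)\gamma(A').
\]
On $A'$ we have $|\int\dot p'\cdot dx|\le CZ^2r\mathsf V(p')$. Shifting by $p'$ gives
\[
\gamma(A^a)\ge\exp\Big(-\tfrac12\int|\dot p'|^2-CZ^2r\mathsf V(p')\Big)\gamma(A').
\]
Thus $\mu_x(A_p,\,S_t\notin W)\le e^{O(1)-\mathsf G/2}\gamma(A^a)$. Now sum over $p$.

For the second estimate, $\gamma(A_p)\le\exp(-\frac12\int|\dot p|^2+C\mathsf V(p))\gamma(A^\circ)$. For $F\in A^\circ$, apply Lemma~\ref{l.LB} to the path $p'+\cc$, with $\Theta=O(Z)$. Integrating over $F$ gives
\[
\mu^{p'}(A',\text{ no mark},\,S_t\notin W)\ge\exp\big(-O(Z^3+Z^2r\mathsf V(p'))\big)\gamma(A^\circ).
\]
Here we used \eqref{e.slack} to bound $Z^C\ep\int|\dot p'|^2$. Removing the weight costs $\frac12\int|\dot p'|^2+CZ^2r\mathsf V(p')$ in the exponent. So $\gamma(A_p)$ is at most $e^{O(Z^3)-\mathsf G/2}$ times the restricted measure of $A^a$. Sum over $p$ again.
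\end{proof}

\subsection{Coupling of the follower}
In the rest of the paper, $B$ denotes a length of the form $Z^Cb$. The innovation process
\[
I_t=F_t-F_0-m\int_0^tE[X_u-F_u\mid\GG_u]\,du
\]
is a $(\GG_t)$-Brownian motion. All $(\GG_t)$-martingales are continuous, since the law of $F$ is equivalent to Wiener measure. Let $\tau$ be the first time at which $F$ ceases to be $Z^8$-slow. Put
\[
\hat M_u=E[M(S_{t_3})\mid\GG_u],\qquad\hat\Lambda_{[u,u']}=\langle\hat M\rangle_{u'}-\langle\hat M\rangle_u-(u'-u)\Id .
\]
Let $N$ start from $0$ at time $t_*$, follow the increments of $\hat M$ until $\tau$, and follow those of $I$ afterwards. We round $t_*$ to a power of two.

\begin{proposition}\label{p.follow}
Let $r\le L^2$, in either setting, and let $t\le4t_2$ be a multiple of $t_*$. Given $\GG_{t_*}$, the path $N$ on $[t_*,t]$ is a block with bounded tail and error $BL$. Its label is its bracket minus $(t-t_*)\Id$. Moreover,
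\[
|N_u-(F_u-F_{t_*})|\le B\qquad\text{for }t_*\le u\le\min(\tau,t).
\]
\end{proposition}

\begin{proof}
Call a time $u\ge t_*$ \emph{calm} if $F$ is $2Z^8$-slow up to $u$. By Proposition~\ref{p.filter}, the drift of $F$ is at most $Bm$ as long as $F$ is $Z^9$-slow. So from a calm time, $F$ remains $Z^9$-slow outside an event of negligible conditional probability. Likewise, from a time $u\le\tau$, later times remain calm. The exceptional events have a negligible effect on the moments below, by (K1) and Cauchy--Schwarz.

For calm $u$ and $0\le s\le Z^Cr^2$, Proposition~\ref{p.filter}(i) and (ii) therefore give
\begin{equation}\label{e.cond}
\begin{aligned}
|E[\Phi(S_{u+s})-F_u\mid\GG_u]|&\le B,\\
\big|E[(\Phi(S_{u+s})-F_u)^{\otimes2}\mid\GG_u]-(r^2+s)\Id\big|&\le B\sqrt{t_*+s}.
\end{aligned}
\end{equation}
Use this in the plain setting at all resolutions, and sum over dyadic times. For $Z^{43}R^2\le s\le s'\le2t_3$ we obtain
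\begin{equation}\label{e.long}
\begin{aligned}
|E_x[\Phi(S_{s'})-\Phi(S_s)]|&\le B,\\
\big|E_x[(\Phi(S_{s'})-x)^{\otimes2}-(\Phi(S_s)-x)^{\otimes2}]-(s'-s)\Id\big|&\le B\sqrt{s'}.
\end{aligned}
\end{equation}
Now apply the Markov property at time $u$, or at the end of the episode in progress. By (ii), that end comes within time $ZR^2$, outside an event of negligible probability. Thus \eqref{e.long} extends \eqref{e.cond} to all $s\le t_3$.

By (K2) and (K3), $E[\chi(S_{t_3})\mid\GG_u]$ is within $1$ of a constant, for calm $u\le4t_2$. So at calm times $\hat M_u=F_u+\text{const}+O(B)$. This proves the last claim. It also gives
\[
|E[\hat\Lambda_{[u,u']}\mid\GG_u]|\le B\sqrt{u'-u}\qquad(t_*\le u\le\tau,\ u'-u\ge t_*).
\]
On an interval of length $t_*$, the martingale $N-I$ oscillates by at most $B$. By Lemma~\ref{l.complete}, these intervals are blocks with error $BL$.

To bound sums of labels, let $Y_k=\sum_{\mathsf I}E[\hat\Lambda_{\mathsf I}\mid\GG_{\min\mathsf I}]$. The sum runs over the dyadic subintervals of $[u,u']$ of length $2^kt_*$. Then $Y_k-Y_{k+1}$ is a sum of martingale differences. Multiply each by the indicator that $\tau$ has not occurred at its start. They are then bounded by $CB\sqrt{2^kt_*}$.

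At the bottom level, stop $\hat M$ when it ceases to be calm. A label is then bounded by $2\sqrt{t_*q}+q$, where $q=\operatorname{tr}\langle\hat M-I\rangle$ has exponential tails at scale $B^2$. Azuma's and H\"older's inequalities over the $O(1)$ levels give, for each matrix entry,
\begin{equation}\label{e.MW}
E[e^{a\hat\Lambda_{[u,u']}};\tau\ge u'\mid\GG_u]\le Ce^{O(a^2B^2(u'-u))},\qquad|a|\le(ZB^2)^{-1}.
\end{equation}
So Lemma~\ref{l.glue}(i) applies.
\end{proof}

\subsection{Coupling with a free endpoint}

\begin{proposition}\label{p.free}
From every $x\in\C$, the walk on $[0,t_2]$ can be coupled with Brownian motion within $E$, w.o.p. Here $E=CE_0$.
\end{proposition}

\begin{proof}
Take $r=r_0$. In this proof $\preceq$ means $\preceq_{CE_0}$, and $\eta$ denotes a negligible number. Let $\mu^\circ_x$ be the law of the conditioned process; for $d=2$ it equals $\mu_x$.

\emph{Step 1: slow paths.} Let $\mathsf S$ be the set of $CZ^7$-slow paths on $[0,t]$, where $t\le3t_2$. Take the Brownian motion of Proposition~\ref{p.follow} on $[t_*,t]$, preceded by an independent piece on $[0,t_*]$. Call it $\beta$. Sample the walk from its conditional law given $F$.

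Given $X\in\mathsf S$, the noise and the first piece of $\beta$ are $Z$-slow, outside an event of negligible probability. Then $\tau>t$ and $|X-\beta|\le CE_0$.

Given $\beta\in\mathsf S$, the follower is $Z$-slow on $[0,t_*]$, outside an event of negligible probability. It then stays close to $\beta$ until $\tau$, which forces $\tau>t$. Proposition~\ref{p.filter}(iii) gives $|X-\beta|\le CE_0$. Therefore
\begin{equation}\label{e.slow}
\mu^\circ_x|_{\mathsf S}\preceq(1+\eta)\gamma,\qquad\gamma|_{\mathsf S}\preceq(1+\eta)\mu^\circ_x,\qquad\gamma|_{\mathsf S}\preceq2\mu_x^\circ|_{\{S_t\notin W\}}.
\end{equation}
With probability at least $L^{-C}$, the conditioned process is $Z$-slow on $[0,t_*]$ and is back at $x$ at time $t_*$. Shifting time, we get $\mu_x|_{\mathsf S}\preceq L^C\gamma$.

\emph{Step 2: fast paths.} Divide $[0,2t_2]$ into windows of length $t_1$, and call a window fast if the path is not $Z^7$-slow on it. By Proposition~\ref{p.crude} and \eqref{e.gain}, both comparisons hold on a fast window with the factor $e^{-Z^5/2}$.

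Fix the set of fast windows. It cuts the path into these windows and the slow stretches between them. We concatenate the kernels provided by Strassen's theorem. Each piece leaves an offset of size at most $CE_0$, which we cancel during the next piece by adding a linear function to the Brownian path. A piece of length $t\ge t_1/2$ has displacement at most $Z\sqrt{Lt}$, w.o.p. So this correction changes the density by at most $\exp(CE_0Z\sqrt{L/t_1})\le C$. It changes oscillations at scale $r$ by less than $r$. Thus the offsets do not accumulate.

When mapping $\gamma$ to the walk, we use the versions that end outside $W$, and apply the Markov property. When mapping the walk to $\gamma$ for $d\ge3$, we first move each window boundary to the next integer time at which the walk is outside $W$. By Lemma~\ref{l.sharp}, it moves by $O(R^2L)\le t_1/2$, w.o.p. We then sum over the possible boundaries of the fast windows.

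With $k\ge1$ fast windows, all these choices and constants cost at most $L^{CKk}$, against the factor $e^{-kZ^5/2}$. Summing over $k$, and using \eqref{e.slow} for $k=0$, we obtain
\[
\mu^\circ_x\preceq(1+\eta)\gamma,\qquad\gamma\preceq(1+\eta)\mu^\circ_x .
\]
By Lemma~\ref{l.iso}, $\mu_x^\circ\preceq\gamma$ on $[0,2t_2]$. This finishes the case $d=2$. For $d\ge3$, the time shift above also gives $\mu_x\preceq L^C\gamma$, with $C=C(d)$.

\emph{Step 3: the start, for $d\ge3$.} An \emph{attempt} consists in waiting until the walk is outside $W$, and then running for time $t_*$. It succeeds if no mark occurs during the run. After a mark we begin a new attempt. Each attempt fails with probability at most $L^{-1/2}$. We give up after $n_0$ failures, or after a failed run that moved farther than $R$. For a large constant $n_0$, giving up has probability at most $2L^{-n_0/2}$.

Suppose we do not give up, and let $\Theta$ be the start of the successful run. Until $\Theta$ the walk stays within $Cn_0R$ of $x$. Afterwards it follows the conditioned law, so it can be coupled with a Brownian motion independent of $\Theta$. By Lemma~\ref{l.sharp}, Lemma~\ref{l.wait} applies to $\Theta$. So this part of the law, once normalized, is $\preceq\gamma$.

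For the remaining part, stop at the $n_0$-th failure, or when the offending run has moved by $R$, and then wait until the walk leaves $W$. This time has exponential tails at scale $R^2$. Replace the initial piece by a Brownian motion confined to a ball of radius $CR$, and use $\mu_y\preceq L^C\gamma$ afterwards. By Cauchy--Schwarz, this part is $\preceq L^{C-n_0/4}\gamma$. Choose $n_0$ so that this factor is less than $1/t_2$, and apply Lemma~\ref{l.iso} once more.
\end{proof}

\subsection{Control of the endpoint}

\begin{proposition}\label{p.block}
From every $x\in\C$, the path $M(S_t)-M(x)$ on $[0,t_2]$ has a label $\Lambda$ and variables $U,\beta$ as in Definition~\ref{d.block}, with bounded tail $n$. The error estimate takes the form
\[
\sup_{t\le t_2}|S_t-x-\beta_t|\le CE\quad\text{w.o.p.}
\]
After a modification on an overwhelmingly unlikely event, $\Lambda$ is subgaussian with norm $B\sqrt{t_2}$. Its mean is $\operatorname{Cov}_xM(S_{t_2})-t_2\Id$.
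\end{proposition}

\begin{proof}
We use the plain setting with $r=ZE$. Here $\hat M_u=E[M(S_u)\mid\GG_u]$.

\emph{Step 1: the label.} Run $\hat M$ until $\tau$, rounded up to a multiple of $t_*$, or until $t_2$. Then reveal the position of the walk. We do so along a continuous martingale, by representing the centred remainder as a function of an auxiliary Brownian motion. Restart the follower, and continue until $t_2$. This gives a continuous martingale ending at $M(S_{t_2})-M(x)$. Let $\Lambda$ be its bracket minus $t_2\Id$, which has the stated mean.

By (K1), (K3) and the Burkholder--Davis--Gundy inequality, each revelation and each interval of length $t_*$ contributes at most $L^C$ to $\Lambda$, w.o.p. Here $C$ does not depend on $K$. A restart has negligible probability, so w.o.p.\ there are at most $L$ of them.

For the remaining contributions, fix the restart times and apply \eqref{e.MW} to each piece. By Cauchy--Schwarz, each restart brings a negligible factor, which pays for the sum over its time. So these contributions have Laplace transform at most $Ce^{O(a^2B^2t_2)}$, in the range of \eqref{e.MW}. For large $K$ the bound on $\Lambda$ follows.

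Let $U$ be as in Definition~\ref{d.block}, and put $s=M(S_{t_2})-M(x)+U$. By completion, $s$ has law $N(0,(n+1)t_2\Id)$. Let $Y=(F_t-F_{t_*})_{t_*\le t\le t_2}$, where $F$ is never restarted.

\emph{Step 2: a Gaussian reference.} Given the walk, sample the Brownian motion $X'$ of Proposition~\ref{p.free}. Let $F'$ be its follower, driven by the same noise and started at an independent point with law $N(0,r^2\Id)$. Then $F'-F'_0$ is a Brownian motion, and $O=X'-F'$ is a stationary Ornstein--Uhlenbeck process. Define $Y'$ from $F'$. W.o.p., $|Y-Y'|\le CE$.

Let $\mathbb G$ be the law of $(X',F',s)$ in which $s-X'_{t_2}$ is an independent $N(0,nt_2\Id)$ vector. Under the true law, given all the other variables, $s$ is Gaussian. W.o.p., its mean is within $L^C$ of $X'_{t_2}$, and its covariance is within $t_2^{0.6}$ of $nt_2\Id$. So, up to an overwhelmingly unlikely event,
\begin{equation}\label{e.ref}
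\text{the law of }(X',F',s)\text{ has density }1+O(t_2^{-1/3})\text{ with respect to }\mathbb G .
\end{equation}

\emph{Step 3: coupling of $(Y,s)$.} Let $\nu$ be the law of $(Y,s)$, and $\nu'$ the law of $(Y',s)$ under $\mathbb G$. By \eqref{e.ref}, $\nu\preceq_{CE}2\nu'$ and $\nu'\preceq_{CE}2\nu$. If $\tau\le t_2$ and $|F'_0|\le Zr$, then $F'$ is not $Z^7$-slow. We may apply \eqref{e.gain} to $F'$ with $s$ fixed, since this changes the conditional density of $s$ by a bounded factor. Therefore, with $\eta$ negligible,
\[
\nu|_{\{\tau\le t_2\}}\preceq_{CE}\eta\nu',\qquad\nu'|_{\{Y'\text{ not }Z^7\text{-slow}\}}\preceq_{CE}\eta\nu .
\]

On $\{\tau>t_2\}$ there is no restart. Split $U$ into four conditionally independent parts. The first completes $\hat M$ on $[0,t_*]$, and the third completes the final revelation, both with added variance $\sqrt{t_2}$. The second is the tail of the block $N$ in Proposition~\ref{p.follow}. The fourth is independent of everything, with variance at least $t_2$.

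By completion, the four resulting sums are independent Gaussian vectors. The Brownian motion $\beta'$ of the block satisfies $|Y-\beta'|\le E$ up to time $\tau$. The vector $s-\beta'_{t_2}$ is Gaussian and independent of $\beta'$. Up to a factor $1+\eta$, w.o.p., the law of $(\beta',s)$ is $\nu'$; the only difference is a correlation of order $e^{-mt_*}$.

Suppose that $\beta'$ is $Z^7$-slow. Then $\tau>t_2$ unless $F$ fails to be $Z$-slow on $[0,t_*]$. That event is independent of $\beta'$ and has negligible probability. Because of the fourth part, conditioning on $s$ multiplies this probability by at most $2$, w.o.p.

We conclude that $\nu\preceq_{CE}(1+\eta)\nu'$ and $\nu'\preceq_{CE}(1+\eta)\nu$. By Lemma~\ref{l.iso}, we can couple $(Y,s)$ with a pair $(Y'',s)$ of law $\nu'$, so that $|Y-Y''|\le CE$.

\emph{Step 4: the path.} Under $\mathbb G$,
\[
E[O_t\mid F'-F'_0]=\int_t^{t_2}e^{-m(u-t)}\,dF'_u .
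\]
Hence $X'=\mathcal A(Y',s)+\zeta$, where $\mathcal A$ is linear and $C$-Lipschitz in $Y'$ for the uniform norm. The Gaussian path $\zeta$ is independent of $(Y',s)$, with variances at most $Ct_*$.

Apply Lemma~\ref{l.iso} conditionally on $(Y',s)$, using \eqref{e.ref}. After moving $X'$ by at most $1$, the same representation holds under the true law. Take $Y''$ conditionally independent of $\zeta$, and put $\beta=\mathcal A(Y'',s)+\zeta$. This is a Brownian motion within $CE$ of the walk, and $s-\beta_{t_2}$ is an independent Gaussian vector. Extend $\beta$ by a bridge ending at $s$.
\end{proof}

\section{Coupling of processes}\label{s.global}

\subsection{Large scales}
Put $\mathsf h=\Gamma(M)-\Id$. The mean label in Proposition~\ref{p.block} is $t_2A_{t_2}\mathsf h(x)$.

\begin{lemma}\label{l.large}
The oscillation of $\chi$ on $\C\cap B(0,T^3)$ is at most $CE$. For starting points in this ball and $n\le T/t_2$,
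\[
E_x\Big|\sum_{j<n}t_2A_{t_2}\mathsf h(S_{jt_2})\Big|\lesssim B\sqrt{nt_2}.
\]
\end{lemma}

\begin{proof}
Let $t=r^2\in[t_2,T^8]$, and let $t'=s^2$ be a power of two with $s\asymp r^{3/5}$. For large $K$, (K2) and \eqref{e.mom} hold at all times $u\ge r$ and all relevant sites, w.o.p. Also $|\chi|\le r^\delta$ there. In Steps~1 and~2, $O(\cdot)$ hides a factor $r^{C\delta}$, with $\delta$ small.

\emph{Step 1: reduction to local fields.} Let $\varphi$ range over the components of $r^j\nabla^j\bar p_t(\cdot-x)$, $j\le2$. Let $f$ range over $\one_\C-\theta$ and the entries of $\one_\C\mathsf c_{t'}/t'$. Put
\[
\xi_t(x)=r\sum_{\varphi,f}\Big|\sum_{\Zd}\varphi f\Big| .
\]
Expand the covariance of $M(S_{t'})$, and apply \eqref{e.cross} with $\phi=\chi$. This gives
\begin{equation}\label{e.h}
\langle\varphi,A_{t'}\mathsf h\rangle=\langle\varphi,\mathsf c_{t'}/t'\rangle-2\operatorname{sym}\sum\nabla\varphi\otimes\chi+O(r^{-6/5}).
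\end{equation}
Harmonicity of $M$ gives $\langle P_{t'}\varphi-\varphi,\chi\rangle=-\langle\varphi,\mathsf m_{t'}\rangle$. On the left,
\[
P_{t'}\varphi-\varphi=\tfrac{t'}2\Delta\varphi+O(r^{-d-1})
\]
with Gaussian decay. On the right, symmetry and the trapezoid rule give
\[
-\langle\varphi,\mathsf m_{t'}\rangle=\tfrac12\sum_yE_y[(\varphi(S_{t'})-\varphi(y))(S_{t'}-y)]=\tfrac12\sum(t'\Id+\mathsf c_{t'})\nabla\varphi+O(s^5/r^4).
\]
The term with $\nabla^3\varphi$ fits in this error, by \eqref{e.mom} and $\int\nabla^3\varphi=0$. Hence, for $j\le1$,
\begin{equation}\label{e.chi}
|t\langle\Delta\varphi,\chi\rangle|\le C\xi_t+O(r^{-1/5}).
\end{equation}

For $t\le T$, integrate $\partial_u\langle\nabla\bar p_u,\chi\rangle$ over $[t,t^2]$ using \eqref{e.chi}, and insert the result in \eqref{e.h}. We have $|A_{t'}\mathsf h|=O(1/s)$, so (K2) lets us replace $\theta^{-1}\bar p_t$ by $p_t$. Averaging over $[t,2t]$ removes $A_{t'}$, with error $O(s/t)$. For $h^t:=P_tA_t\mathsf h$, we obtain
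\begin{equation}\label{e.ht}
\sqrt t\,|h^t(x)|\le C\int_t^{4t^2}\sqrt{t/u}\;\xi_u(x)\,\frac{du}u+t^{-c}.
\end{equation}

\emph{Step 2: the size of $\xi_t$.} After truncation and localization, $\one_\C\mathsf c_{t'}/t'$ has size $O(1/s)$ and range $O(s)$. Its mean is $O(s^{-2})$ by \eqref{e.bias}. For $d\ge3$, Hoeffding's inequality gives $\xi_t\le t^{-c}$, w.o.p. The density field is easier.

Let $d=2$, and let $\varsigma_{t'}^2$ be the sum over $\Zd$ of the covariances of one entry of this field. For $\varphi=\bar p_t$,
\[
\operatorname{Var}\Big(r\sum\varphi f\Big)=c\,\varsigma_{t'}^2+O(r^{-1/5}).
\]
Subtract the identities \eqref{e.h} for $t'$ and $2t'$, and use $A_{2t'}-A_{t'}=\frac12(P_{t'}-1)A_{t'}$. The two weighted averages differ by $O(r^{-6/5})$. Hence $|\varsigma_{2t'}-\varsigma_{t'}|\le t'^{-c}$ for all large dyadic $t'$, and $\varsigma_{t'}$ is bounded.

Now split $r\sum\varphi f$ into squares of side $s^{1.1}$, coloured with four colours so that squares of one colour are independent. Each square contributes at most $r^{-1/5}$, and the variances have bounded sum. By Bernstein's inequality, $\xi_t$ has uniformly Gaussian tails up to level $L$. The density field has summable covariances and is treated in the same way.

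Thus $\xi_t\lesssim\sqrt L$ w.o.p. Up to a negligible error, $\xi_t$ has range $rL$. So, by Hoeffding's inequality, the average of $\xi_t^2$ over any ball of radius at least $rL^5$ is at most $C$, w.o.p.

For $u\le T$, let $\eta_u(y)=u^{-d/2}e^{-|y-x|/\sqrt u}$, and let $\bar\xi_t$ be the norm of $\sqrt t\,h^t$ in $\ell^2(\eta_u)$. By \eqref{e.ht}, in every dimension,
\begin{equation}\label{e.sum}
\sum_{t\in[t_2,u]\text{ dyadic}}\bar\xi_t^2\lesssim b^2 .
\end{equation}
Indeed, for $d=2$ there are $O(1)$ top scales contributing $O(L)$ each, and at most $CL$ other scales contributing a constant each.

\emph{Step 3: the corrector.} We have $\chi-P_{t_3}\chi=-\mathsf m_{t_3}$. By Proposition~\ref{p.free} and \eqref{e.long}, this is at most $CE$. By (K2), $P_t\chi$ is within $t^{-1/3}$ of $\theta^{-1}\langle\bar p_t(\cdot-x),\chi\rangle$. Integrate \eqref{e.chi} with $j=0$ from $t_3$ to $T^8$. The total change is $O(1)$ for $d\ge3$ and $O(L^{3/2})$ for $d=2$. At time $T^8$, the average is constant on $B(0,T^3)$ up to $1$. This proves the first claim.

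\emph{Step 4: the sum.} It suffices to treat the range $n\le j<2n$ for dyadic $n$. Put $u=nt_2$ and $P=P_{t_2}$. By (K1) and (K2), the law of $S_{jt_2}$ is at most $C\eta_u$.

We have $A_{t_2}\mathsf h-h^{t_2}=(1-P)A_{t_2}\mathsf h$ and $h^{2t}=\frac12(P_t+P_{2t})h^t$. Therefore
\[
A_{t_2}\mathsf h=h^u+(1-P)\psi,\qquad\psi=A_{t_2}\mathsf h+\sum_{t_2\le t<u}\psi_t,
\]
where $\psi_t$ is a combination of the $P^ih^t$, $i<2t/t_2$, with coefficients in $[0,1]$. In $\ell^2(\eta_u)$, the operators $P_v$ with $v\le2u$ are bounded, by \eqref{e.davies}. Hence
\[
\|\psi_t\|\le C\bar\xi_t\sqrt t/t_2,\qquad\|(1-P)\psi_t\|\le C\bar\xi_t/\sqrt t .
\]
Also $|A_{t_2}\mathsf h|\lesssim B/\sqrt{t_2}$, by Proposition~\ref{p.block}.

Let $\mathcal Q(f)=\sum_{y,z}(\eta_u(y)+\eta_u(z))P(y,z)(f(z)-f(y))^2$. Summation by parts gives
\[
|\mathcal Q(f,f')|\le C\|f\|\big(\|(1-P)f'\|+n^{-1/2}\mathcal Q(f')^{1/2}\big).
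\]
So $|\mathcal Q(\psi_t,\psi_{t''})|\le C\bar\xi_t\bar\xi_{t''}\sqrt{t/t''}/t_2$ for $t\le t''$. By \eqref{e.sum}, $\mathcal Q(\psi)\lesssim B^2/t_2$.

The sum of $(1-P)\psi(S_{jt_2})$ consists of two boundary terms and a martingale of variance at most $Cn\mathcal Q(\psi)$. After multiplication by $t_2$, each of these has $L^2$ norm $O(B\sqrt u)$. The same holds for the sum of $t_2h^u(S_{jt_2})$.
\end{proof}

\subsection{Coupling in finite horizon}

\begin{proposition}\label{p.finite}
With $\mathbb P$-probability at least $1-1/T$, the following holds for all $x\in\C\cap B(0,T^2)$. The walk from $x$ can be coupled with Brownian motion on $[0,T]$ so that, w.o.p., the distance is at most $CR$ for $d\ge3$, and at most $Z^{C_*+101}R$ for $d=2$.
\end{proposition}

\begin{proof}
Stop the walk if it leaves $B(0,T^3)$. By Proposition~\ref{p.block} and Lemma~\ref{l.large}, $M(S)$ is a concatenation of blocks of length $t_2$ and error $CE$.

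The centred labels are subgaussian martingale differences. Their conditional means form the additive functional of Lemma~\ref{l.large}, whose terms are $O(B\sqrt{t_2})$. Its first moment bound is uniform in the starting point. Applying the Markov property at successive crossings gives exponential tails at scale $O(B\sqrt{nt_2})$.

To bound the Laplace transform at $a$, cut time into pieces on which this scale is $c/|a|$. Each piece contributes a constant factor. So the sum of the labels over $\mathsf I$ is conditionally subgaussian, with norm $O(B\sqrt{|\mathsf I|})$.

Lemma~\ref{l.glue}(ii) gives the error $CE+O(BL)$, which is at most $CE$ by \eqref{e.slack}. Lemma~\ref{l.large} replaces $M(S)$ by $S$.
\end{proof}

\subsection{Coupling in infinite horizon}

\begin{proof}[Proof of Theorem~\ref{t.upper}]
Let $T_k=e^{2^k}$. By the Borel--Cantelli lemma, Proposition~\ref{p.finite} holds at horizon $T_k$ for all large $k$. For $d=2$, we let $\kappa=\kappa_k$ tend to zero slowly enough that this remains true.

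Given the past up to time $T_{k-1}$, couple the increments on $[T_{k-1},T_k]$ by that proposition, started from $S_{T_{k-1}}$. When it does not apply, take them independent. For large $k$, outside an event of probability $T_k^{-10}$, the error on this interval is at most $C2^{k\alpha}$ for $d\ge3$, and $2^{k(3/2+o(1))}$ for $d=2$. The exceptional events have summable probabilities. By Cauchy--Schwarz, they also make a summable contribution to the mean. The errors grow geometrically and $\log T_k=2\log T_{k-1}$, so summing over $k$ proves both bounds.
\end{proof}

\section{Optimality of the rate}\label{s.lower}

\begin{proof}[Proof of Theorem~\ref{t.lower}]
\emph{Step 1: a trap.} Fix a large integer $n$, a site $x$ and a coordinate direction $e$. Let $Q$ be a cube of side $\lfloor n^{1/(d-1)}\rfloor$, lying beyond $x+ne$, with $x+(n+1)e$ on its nearest face. Open the segment from $x$ to $x+(n+1)e$. Close all other edges that touch its interior or leave $Q$. Open all edges that join two sites of the inner boundary of $Q$. This has probability at least $e^{-Cn}$.

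Each site of $Q$ is connected to the inner boundary with probability at least $\theta$. So, with conditional probability at least $\theta/2$, the dead end $D$ behind $x$ contains at least $\theta|Q|/2$ sites of $Q$.

Consider the test function that is linear along the segment and equal to $1$ on $D\cap Q$. It shows that the principal Dirichlet eigenvalue of $D$ is at most
\[
\frac C{n|Q|}\le\frac C{n^{2\alpha}}.
\]
From the maximum point of the eigenfunction, the walk therefore stays in $D$ for time $n^{2\alpha+1}$ with probability at least $e^{-Cn}$. From $x+e$, it reaches that point before $x$ with probability at least $1/|D|$, by the resistance bound.

\emph{Step 2: the walk finds a trap.} Work under the joint law of the configuration and the walk. Consider the first visit to a site $x$ with $|x-y|_\infty=10nj$. The edges needed for an outward trap at $x$ do not touch any previously visited site. So, conditionally on the past trajectory, with probability at least $e^{-Cn}$ the walk stays within $\ell^\infty$-distance $3n$ of $x$ for the next $n^{2\alpha+1}$ units of time. This event is decided before the visit with index $j+1$.

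By the Borel--Cantelli lemma, almost surely on $\{y\in\C\}$, for all large $n$ one of the first $e^{2Cn}$ trials succeeds. On an infinite connected subgraph of $\Zd$, the mean exit time from a box of radius $N$ is at most $CN^{2d}$. So the successful trial ends before time $e^{C'n}$, for all large $n$. By Fubini's theorem, this holds almost surely for the walk, for almost every $\omega$.

\emph{Step 3: Brownian motion cannot follow.} Partition $[0,e^{C'n}]$ into intervals of length $n^{2\alpha}$. For $\eta>0$, the probability that $n-1$ consecutive increments of $\bar B$ all have size at most $\eta n^\alpha$ is at most $e^{C'n}(C\eta)^{n-1}$. For small $\eta$ this is summable in $n$.

So almost surely, for all large $n$, one increment of $\bar B$ during the successful trial exceeds $\eta n^\alpha$. The corresponding increment of the walk is at most $Cn$. Both statements concern only the marginal laws. Hence, under any coupling,
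\[
\sup_{t\le e^{C'n}}|S_t-\bar B_t|\ge\tfrac12(\eta n^\alpha-Cn)
\]
for all large $n$. Since $\alpha>1$, the choice $n=\lfloor(\log T)/C'\rfloor$ proves the theorem.
\end{proof}

\end{document}
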